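\documentclass[11pt]{amsproc}
\usepackage{amssymb}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[subsection]{Remarks}
\renewcommand\labelenumi{(\roman{enumi})}

\title[Non-rational threefold singularities]
{Non-rational threefold hypersurface singularities
and simple $K3$ singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
An isolated hypersurface singularity of dimension three is shown to be
non-rational if and only if it deforms to a simple $K3$ singularity.
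The proof rests on a corrected form of Reid's conjectural criterion for
canonical hypersurface singularities. As a consequence, such a singularity
is rational whenever its Milnor number is less than $81$, and this bound
is sharp.
\end{abstract}
\maketitle

\section{Introduction}
This paper determines the boundary of the class of rational singularities
among isolated hypersurface singularities of dimension three. For surfaces
the answer is classical: an isolated singularity in $\CC^3$ which is not
Du Val deforms to a simple elliptic one \cite{S}, \cite{AGV}, \cite{D}.
The three-dimensional analogues of simple elliptic singularities are the
simple $K3$ singularities of Ishii and Watanabe \cite{IW}. We prove that
they play the same role.

The difficulty is that in dimension three non-rationality cannot always be
seen on a Newton polyhedron. Our first theorem describes what has to be
added, and the second is the main result. The notation is explained in
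Section~\ref{prel}.

\begin{theorem}\label{main1}
Let $F=\{f=0\}\subset(\CC^4,0)$ be an isolated singularity which is not
rational. Then at least one of the following holds:
\begin{enumerate}
\item
in some analytic coordinates there are positive rational weights $w$ with
$w(f)\ge w_1+w_2+w_3+w_4$;
\item
$\ord f=3$, and there are analytic coordinates $x,y,z,t$ and a rational
number $0<\alpha<1$ such that $f$ is a power series in $x,z,t,y$ and
$q:=xz-t^2$ all of whose monomials have weight $\ge6$, where
\[
\operatorname{wt}(x,z,t,y,q)=(2\alpha,\ 2-2\alpha,\ 1,\ 2,\ 3).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{main2}
For an isolated singularity $F=\{f=0\}\subset(\CC^4,0)$ the following
conditions are equivalent:
\begin{enumerate}
\item
$F$ is not rational;
\item
$f$ satisfies {\rm\ref{main1}(i)} for one of Reid's $95$ weight systems,
or {\rm\ref{main1}(ii)} for one of the six values
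$\alpha=\frac12,\frac35,\frac58,\frac23,\frac34,\frac56$;
\item
there is a germ $g$ such that $f+\varepsilon g$ defines a simple $K3$
singularity at the origin for all small $\varepsilon\ne0$;
\item
$F$ deforms to a simple $K3$ singularity.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
A non-rational isolated hypersurface singularity of dimension three has
Milnor number $\mu\ge81$. Equality holds exactly for ordinary quadruple
points.
\end{corollary}

\begin{remarks}
\begin{enumerate}
\item
Reid \cite[\S4]{R} showed that \ref{main1}(i) implies that $F$ is not
canonical, and conjectured the converse. The converse is true for Newton
non-degenerate $f$. Non-degenerate simple $K3$ singularities were classified
by Yonemura \cite{Y}; their weights are Reid's $95$. See also \cite{IP} for
weighted blowups of exceptional hypersurface singularities.
\item
Ishii \cite{I} disproved Reid's conjecture by means of singularities such as
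$y^3+(x^2+z^2+t^2)^2+x^6+z^6+t^6$. So case \ref{main1}(ii) cannot be
omitted. By Theorem~\ref{main1}, every isolated three-dimensional
counterexample is of this kind, and the conjecture holds for isolated
threefold points of multiplicity $\neq3$.
\item
To the best of our knowledge, Theorem~\ref{main2} was not known without a
non-degeneracy assumption. Our arguments are specific to hypersurfaces of
dimension three, and we make no claim in higher dimension or codimension.
\item
The idea of optimizing weights over all coordinate systems is Varchenko's
\cite{V}. We combine it with the normality of minimal log canonical centers
\cite{Ka}. The link between the $95$ weights and canonical quotient
singularities, used in Lemma~\ref{toric}, also appears in \cite{CG}.
\end{enumerate}
\end{remarks}

Section~\ref{prel} collects the tools. Theorem~\ref{main1}, which is the main
step, is proved in Section~\ref{proof1}. In Section~\ref{proof2} we deduce
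Theorem~\ref{main2} and Corollary~\ref{cor}. The six additional weight
systems are listed in Section~\ref{tabl}.

\section{Preliminaries}\label{prel}
We work over $\CC$ and use the terminology of \cite{KM}.

\subsection{Notation}
The maximal ideal of the origin is $\mm$. For $u\in\RR^n_{\ge0}$ put
$|u|=\sum u_i$, and let $u(g)$ be the least $u$-weight of a monomial of $g$.
For positive weights $w$, the initial form of $g$ is $g_w$. Once positive
weights are fixed, \emph{homogeneous} means weighted homogeneous.
A smooth subvariety through $0$ which is invariant under the corresponding
$\CC^*$-action is a coordinate subspace in suitable homogeneous coordinates.

We write $c(g)$ for the log canonical threshold at $0$, and call $g$
\emph{lc} if $c(g)=1$. Recall from \cite[\S8]{K} that
\[
c(g)\ge c(g_w),\qquad c(x^2+h)=\min\{1,\tfrac12+c(h)\},
\]
where $h$ does not depend on $x$. A Gorenstein singularity is rational if and
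only if it is canonical, and rationality is an open condition in flat
families \cite{E}.

\begin{definition}[cf. \cite{IW}]
A \emph{simple $K3$ singularity} is an isolated Gorenstein log canonical
threefold singularity having exactly one exceptional divisor of
discrepancy~$-1$.
\end{definition}

\begin{lemma}\label{cone}
Let $G=\{g=0\}\subset\CC^n$ be homogeneous of degree $d$ for positive
rational weights $w$, and let $cd<|w|$. If $(\CC^n,cG)$ is lc outside $0$,
then it is lc, and $0$ is not an lc center.
\end{lemma}
\begin{proof}
We may take the $w_i$ to be coprime integers. Let $Y\supset E$ be the weighted
blowup. The pair $(Y,E+cG_Y)$ is locally a finite quotient of the product of
$(\CC,0)$ and a slice of $(\CC^n\setminus0,cG)$. Hence it is lc. In the crepant
pull-back of $K+cG$ the coefficient of $E$ is $1-|w|+cd<1$.
\end{proof}

\begin{lemma}\label{double}
Let $G\in\CC\{x,y,t\}$ have order $2$ and not be lc. Then the quadratic part of
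$G$ is a square, say $x^2$. The cubic part of $G(0,y,t)$ is zero or a cube.
If it is $y^3$, and $2\lambda$ is the coefficient of $xt^2$ in $G$, then $G$ has
weight $\ge6$ for the weights $(3,2,1)$ of the coordinates $(x+\lambda t^2,y,t)$.
\end{lemma}
\begin{proof}
No initial form of $G$ is lc. This excludes quadratic parts of rank $\ge2$.
The initial form for $(3,2,2)$ is $x^2+C(y,t)$, and $c(C)\ge1/2$ for a non-zero
binary cubic which is not a cube. In the coordinates $(x+\lambda t^2,y,t)$ the
only monomials of weight $<6$ that can occur are $t^4$, $yt^3$, $t^5$.
The first of them that occurs gives an initial form of type
$E_6$, $E_7$, $E_8$, respectively. These are lc.
\end{proof}

\begin{lemma}\label{weier}
Let $g=q^2+y^3+g_4(a,b)y+g_6(a,b)$ be a homogeneous polynomial in $a,b,y,q$
which is not lc at some point other than $0$. Then there is an irreducible
homogeneous $p(a,b)$ with $p^4\mid g_4$ and $p^6\mid g_6$.
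\end{lemma}
\begin{proof}
The hypersurface is smooth along $\{a=b=0\}\setminus0$, so $(a,b)\ne0$ at our
point. Let $p=0$ be the closure of the $\CC^*$-orbit of $(a,b)$, and let $s$ be a
parameter on a disc transversal to it. Then $q^2+y^3+g_4(s)y+g_6(s)$ is not lc at
the point. By Lemma~\ref{double} its quadratic part is $q^2$, which forces $y=0$
there. Its cubic part has no term $y^2s$, hence equals $y^3$. The last assertion
of Lemma~\ref{double} now gives $s^4\mid g_4$ and $s^6\mid g_6$.
\end{proof}

\subsection{Conic valuations}\label{conic}
Fix coordinates $x,y,z,t$ on $X=(\CC^4,0)$ and put $q=xz-t^2$. The local ring is
free over $\CC\{x,y,z,q\}$ with basis $1,t$. Thus each germ has a unique expansion
in the \emph{standard monomials} $x^iz^jt^{\epsilon}y^kq^l$, $\epsilon\in\{0,1\}$.
For $0\le\alpha\le1$, $\beta=1-\alpha$ and $N\ge4$, assign the weights
\begin{equation}\label{wts}
\operatorname{wt}(x,z,t,y,q)=(2\alpha,\ 2\beta,\ 1,\ N/3,\ N/2).
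\end{equation}
The weight of a standard monomial is an affine function of $(\alpha,N)$.
Let $v_{\alpha,N}(f)$ be the least weight in the expansion of $f$.
Condition \ref{main1}(ii) says that $v_{\alpha,6}(f)\ge6$.

Let $0<\alpha<1$. For $N=4$ we get a monomial valuation. For $N>4$ the relation
$t^2=xz-q$ shows that $v=v_{\alpha,N}$ is a valuation with graded ring
\[
\CC[x,z,t,y,q]/(xz-t^2)=\CC[a^2,b^2,ab,y,q].
\]
We call it \emph{conic}. Its initial forms $f_v$ are viewed as polynomials in
$a,b,y,q$ which are even in $(a,b)$; here $\deg a=\alpha$ and $\deg b=\beta$.
Put $A(v)=1+5N/6$, the sum of the degrees of $a,b,y,q$.
For a monomial valuation $w$ put $A(w)=|w|$.

We shall change coordinates by means of the following observation. Suppose that a
valuation $v$ satisfies $v(q)>2v(t)$, and that the initial forms of $y,z,t,q$ are
algebraically independent. Then the initial form of $x$ is that of $t^2/z$, so the
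standard monomials have linearly independent initial forms. Hence $v$ is computed
by the expansion in these coordinates.

\begin{lemma}\label{blowup}
Let $F=\{f=0\}\subset X$ be an isolated singularity. Let $v$ be a monomial or conic
valuation with positive rational weights, let $X_0$ be the spectrum of its graded
ring, and put $F_0=\{f_v=0\}\subset X_0$.
\begin{enumerate}
\item
If $v(f)<A(v)$ and the polynomial $f_v$ is lc, then $F$ is rational.
\item
If $v(f)=A(v)$ and $F_0$ has rational singularities outside the vertex, then $F$ is
a simple $K3$ singularity.
\end{enumerate}
\end{lemma}
\begin{proof}
By finite determinacy we may take $f$ to be a polynomial. Let $\xi$ stand for the
four coordinates in the monomial case, and for $(x,z,t,y,q)$ in the conic case.
Rescale $v$ and $A(v)$ so that the $v(\xi_i)$ are coprime integers. Let
$\mathcal X$ be $\CC^4\times\CC_s$, respectively
\[
\{xz-t^2=s^{v(q)-2v(t)}q\}\subset\CC^5\times\CC_s .
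\]
Its divisor $\{s=0\}$ is $X_0$. Define $\pi\colon\mathcal X\to X$ by
$\xi_i\mapsto s^{v(\xi_i)}\xi_i$. For generators $\omega$ of the canonical sheaves,
\begin{equation}\label{forms}
\pi^*f=s^{v(f)}f^\sharp,\qquad f^\sharp|_{X_0}=f_v,\qquad
\pi^*\omega_X\wedge\frac{ds}{s}=s^{A(v)}\frac{\omega_{\mathcal X}}{s}.
\end{equation}
Put $\mathcal F=\{f^\sharp=0\}$. The quotient of $\mathcal X\setminus\{\xi=0\}$ by
$\CC^*$ is the weighted blowup $\sigma\colon Y\to X$. Let $E$ be its exceptional
divisor and $F_Y$ the proper transform of $F$. Locally $(Y,E+F_Y)$ is a crepant
finite quotient of a slice of $(\mathcal X,X_0+\mathcal F)$, and by \eqref{forms}
\[
K_Y+E+F_Y=\sigma^*(K_X+F)+\bigl(A(v)-v(f)\bigr)E .
\]

(i) In the conic case the double cover $\CC^4\to X_0$ is \'etale in codimension one.
So in both cases $(X_0,F_0)$ is lc. By inversion of adjunction \cite{Kk},
$(\mathcal X,X_0+\mathcal F)$ is lc near $X_0$. Hence $(Y,E+F_Y)$ is lc near $E$
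\cite[5.20]{KM}. Every divisor over $0$ thus has discrepancy $>-1$ for $(X,F)$.
Therefore $(X,F)$ is plt and $F$ is rational.

(ii) Off $\{\xi=0\}$ the Cartier divisor $F_0\subset\mathcal F$ is canonical, so
$(\mathcal F,F_0)$ is plt near it \cite[5.50]{KM}. The cone $F_0$ is normal, hence
$S=E\cap F_Y$ is irreducible. It follows that $(F_Y,S)$ is plt. Taking residues in
\eqref{forms} gives $K_{F_Y}+S=\sigma^*K_F$. So $S$ has discrepancy $-1$ and all
other exceptional divisors have discrepancy $>-1$.
\end{proof}

Recall that the \emph{age} of a diagonal matrix with eigenvalues
$e^{2\pi i\theta_j}$, $0\le\theta_j<1$, is $\sum\theta_j$. We need the classification
of canonical cyclic quotients of dimension three.

\begin{theorem}[\cite{II}; see \cite{M} for the isolated case]\label{cyclic}
Suppose that every non-trivial element of the cyclic group $\frac1r(a_1,a_2,a_3)$ of
order $r$ has age $\ge1$. Then $r$ divides $a_1+a_2+a_3$, or $r$ divides the sum of
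two of the $a_i$, or the group is, up to the choice of generator and the order of
coordinates, one of
\[
\tfrac1{4n}(1,2n+1,-2)\ \ (n\ge2),\qquad \tfrac19(1,4,7),\qquad \tfrac1{14}(1,9,11).
\]
\end{theorem}

Each of the last three groups has an element of age $1$ with all $\theta_j>0$, namely
$\frac1{4n}(2,2,4n-4)$, $\frac19(3,3,3)$ and $\frac1{14}(2,4,8)$.

\section{Proof of Theorem~\ref{main1}}\label{proof1}

\subsection{Notation}
Throughout this section $f$ defines a non-rational isolated singularity, $J$ is its
Jacobian ideal and $\mu$ is its Milnor number. Thus $\mm^\mu\subset J$.
If $\ord f\ge4$, then \ref{main1}(i) holds for $w=(1,1,1,1)$. So we assume that
$\ord f\le3$.

Given a germ $g$, consider all coordinate systems and all positive weights $w$ with
$w(g)\ge1$. We call $w$ \emph{optimal} if $|w|$ is minimal among them.

\begin{lemma}\label{opt}
\begin{enumerate}
\item
Suppose that for some $\delta>0$ the infimum of $|w|$ is unchanged by requiring
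$w_i\ge\delta$ for all $i$. Then a rational optimal weight exists.
\item
If $w$ is optimal, then $u(g_w)\le|u|/|w|$ for all $u\ge0$ and in all homogeneous
coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $\delta$ rational. Only monomials of degree $<1/\delta$ impose conditions.
So, as the coordinates vary, only finitely many rational linear programs occur.

(ii) We have $w(g)=1$, and $(w+\varepsilon u)(g)=1+\varepsilon u(g_w)$ for small
$\varepsilon>0$. Minimality gives $|w|+\varepsilon|u|\ge|w|(1+\varepsilon u(g_w))$.
\end{proof}

We shall also use the following fact. Let a form of degree $k$ in some of the
variables have coefficients in $\CC[z]$ and be homogeneous. If at $z=1$ it is the
$k$-th power of a non-zero linear form, then it equals $z^j\ell^k$, where $\ell$ is a
homogeneous linear form with coprime coefficients. These coefficients are monomials in
$z$, so one of them is a non-zero constant, and $\ell$ can serve as a coordinate.

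\subsection{Double points}
Let $f=x^2+g(y,z,t)$. If $\ord g=2$, then $F$ is rational by Lemma~\ref{blowup}(i) with
weights $(1,1,1,1)$. If the cubic part $g_3$ is non-zero and not a cube, then
$c(g_3)\ge1/2$ by Lemmas~\ref{cone} and \ref{double}, and we conclude in the same way
with weights $(3,2,2,2)$. Hence $g_3$ is $0$ or $y^3$, and $w=(\frac13,\frac14,\frac14)$
satisfies $w(g)\ge1$.

Any $w$ with $w(g)\ge1$ and $|w|\le5/6$ has value $\ge1/6$ on the partial derivatives of
$g$, so $w_i\ge1/(6\mu)$. Thus $g$ has a rational optimal weight $w$. If $|w|\le1/2$, then
\ref{main1}(i) holds for $(\frac12,w)$. Suppose that $|w|>1/2$. Then
\begin{equation}\label{star2}
u(g_w)<2|u|\quad\text{for all } u\ge0,\ u\ne0,\text{ in all homogeneous coordinates.}
\end{equation}
By Lemma~\ref{blowup}(i) we have $c:=c(g_w)<1/2$. Let $W$ be the minimal lc center of
$(\CC^3,c\{g_w=0\})$ through $0$. It is $\CC^*$-invariant, normal \cite[1.6]{Ka}, and
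different from $\{0\}$ by Lemma~\ref{cone}.

If $W$ is a surface $\{p=0\}$, then $p^3\mid g_w$. As $\ord g_w\le5$ by \eqref{star2},
$p$ is a coordinate. This contradicts \eqref{star2}.

If $W$ is a curve, it is smooth and we may take it to be the $z$-axis. Apply
Lemma~\ref{double} to $x^2+g_w(y,1,t)$. Either $g_w$ has order $\ge4$ in $(y,t)$, or,
after a homogeneous change of $y,t$, it has weight $\ge6$ for
$\operatorname{wt}(y,t,z)=(2,1,0)$. Both possibilities contradict \eqref{star2}.
So \ref{main1}(i) holds for double points.

\medskip
From now on $\ord f=3$.

\begin{lemma}\label{exist}
The germ $f$ has a rational optimal weight.
\end{lemma}
\begin{proof}
Let $w(f)\ge1$ and $w_1\ge\dots\ge w_4$. Put $\gamma=1/(\mu+1)$.
If $w_1\le1-\gamma/2$, then $w(J)\ge\gamma/2$, so $w_4\ge\gamma/(2\mu)$.

Let $w_1>1-\gamma/2$. The restriction of $f$ to $x_1=0$ has order $\le\mu+1$, since
otherwise Nakayama's lemma would give $\mm^\mu\subset(x_1,\partial f/\partial x_1)$.
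Hence $w_2\ge\gamma$. Put
\[
w'=(w_1-\gamma/2,\ w_2,\ w_3+\gamma/4,\ w_4+\gamma/4).
\]
Monomials divisible by $x_1^2$ or $x_1x_2$ have $w'$-weight $\ge1$. The other monomials
of $f$ have degree $\ge3$, so their weight does not drop. Thus $w'(f)\ge1$, $|w'|=|w|$ and
$w'_i\ge\gamma/4$. Now use Lemma~\ref{opt}(i).
\end{proof}

Fix such a weight $w$. If $|w|\le1$, we are in case \ref{main1}(i). Assume that $|w|>1$,
and put $h=f_w$. By Lemma~\ref{blowup}(i), $h$ is not lc. By Lemma~\ref{opt}(ii),
\begin{equation}\label{star}
u(h)<|u|\quad\text{for all } u\ge0,\ u\ne0,\text{ in all homogeneous coordinates.}
\end{equation}
In particular $\ord h=3$. These two properties determine the shape of $h$.

\begin{proposition}\label{key}
In suitable homogeneous coordinates, and up to a constant factor,
\[
h=q^2+y^3+R,\qquad q=xz-t^2,\qquad v_{1,6}(R)\ge7 .
\]
\end{proposition}

For the proof put $c=c(h)<1$, and let $W$ be the minimal lc center of $(\CC^4,c\{h=0\})$
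through $0$. As before, $W$ is normal, $\CC^*$-invariant and of positive dimension.
The polynomial $h$ is not lc at any point of $W$. If $W=\{p=0\}$ is a divisor, then
$p^2\mid h$. So $p$ is a coordinate, contrary to \eqref{star}. The other two cases are
treated in \ref{dim2} and \ref{dim1}.

\subsection{Case $\dim W=2$}\label{dim2}
Let $I$ be the ideal of $W$. The surface $W$ is Cohen--Macaulay and smooth outside $0$.
Along $W$ we have $h=0$ and $dh=0$, and the Hessian of $h$ has rank $\le1$.

We claim that $h\in I^2$. This is clear outside $0$. Take a free resolution
$0\to M_1\to M_0\to I\to0$. The complex
\[
0\to\Lambda^2M_1\to M_1\otimes M_0\to S^2M_0
\]
has cokernel $S^2I$. Outside $0$ it is a resolution of $S^2I=I^2$, because there $I$ is
locally generated by a regular sequence. By the acyclicity lemma it is a resolution
everywhere. So $S^2I$ has depth $\ge2$ at $0$. Therefore $S^2I=I^2$, and sections of
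$I^2$ extend over $0$. This proves the claim.

As $\ord h=3$, the ideal $I$ contains a coordinate $y$, so $I=(y,p)$ with $p=p(x,z,t)$.
If $p$ were a coordinate too, \eqref{star} would fail for $u=(1,1,0,0)$. Hence
$p\in\mm^2$. Write
\[
h=ry^2+2r'yp+r''p^2
\]
with homogeneous coefficients. The condition on the Hessian reads $rr''-r'^2\in I$.
We have $r\in\mm$, and hence $r'\in\mm$. Give $y$ weight $2$ and the other variables
weight $1$. The first two terms of $h$ have weight $\ge5$, so by \eqref{star} the third has
weight $\le4$. Thus $r''$ is a non-zero constant, say $1$.

Put $p_1=p+r'y$ and write $r-r'^2=r_1y+2r_2p_1$ with homogeneous $r_1,r_2$. Then
\[
h=(p_1+r_2y^2)^2+(r_1-r_2^2y)\,y^3 .
\]
Since $\ord h=3$, the coefficient of $y^3$ here is a non-zero constant. So we may write
$h=q^2+y^3$, where $q-p\in y\,\mm$.

Suppose that the quadratic part of $p$ is degenerate, say independent of $t$. Then
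$u(x,z,t,y)=(3,3,2,4)$ gives $u(h)\ge12=|u|$, contrary to \eqref{star}. So it is
non-degenerate. The $\CC^*$-equivariant splitting lemma gives $q=xz-t^2+\varphi(y)$ after a
homogeneous change of $x,z,t$. Finally $\varphi=0$, because $\deg q=\frac32\deg y$.
This is Proposition~\ref{key} with $R=0$.

\subsection{Case $\dim W=1$}\label{dim1}
We may take $W$ to be the $z$-axis. The germ $G=h|_{z=1}$ is not lc, and it has order $2$
by \eqref{star}. We apply Lemma~\ref{double} to it. In this subsection weights are listed in
the order $(x,y,t,z)$.

We may assume that the part of $h$ quadratic in $x,y,t$ is $z^jx^2$. The cubic part of
$G(0,y,t)$ is not zero, by \eqref{star} for $u=(2,1,1,0)$. So we may assume that the
corresponding part of $h$ is $z^iy^3$. Let $2\lambda z^kxt^2$ be the term of $h$ in $xt^2$.
If $\lambda=0$ or $k\ge j$, then $x+\lambda z^{k-j}t^2$ is a homogeneous coordinate, and
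\eqref{star} fails for $u=(3,2,1,0)$. Hence $\lambda\ne0$ and $e:=j-k\ge1$. Rescale $t$ so that
$\lambda=-1$, and put
\[
q=z^ex-t^2 .
\]
Let $\nu$ be the monomial valuation of $\CC[q,y,t,z^{\pm1}]$ with $\nu(q,y,t,z)=(3,2,1,0)$.
By Lemma~\ref{double} and homogeneity, $\nu(h)\ge6$. As in \ref{conic}, expand $h$ in
monomials in $x,y,z,t,q$ having degree $\epsilon\le1$ in $t$. If such a monomial has degree $m$
in $(x,y)$ and degree $l$ in $q$, then its value is $2m+3l+\epsilon$, and there is no
cancellation. So every monomial of $h$ satisfies
\begin{equation}\label{six}
2m+3l+\epsilon\ge6 .
\end{equation}

For $u=(3,3,2,1)$ we have $u(q)=4$, and every monomial satisfying \eqref{six}, except $q^2$,
has $u$-weight $\ge9$. So $q^2$ occurs in $h$, and we normalize its coefficient to $1$.
If $e\ge2$, then for $u=(4,4,3,1)$ we have $u(q)=6$ and $u(h)\ge12$, which is impossible.
Hence $q=xz-t^2$ and $\nu=v_{1,6}$. Collecting the monomials of value $6$, we get
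\[
h=q^2+2qtL+\Phi+R,\qquad \nu(R)\ge7,
\]
where $L$ is a linear and $\Phi$ a cubic form in $x,y$ over $\CC[z]$.

Replace $t$ by $t-L/2$. This replaces $q$ by $q+tL-L^2/4$, whose square is $q^2+2qtL+xzL^2$
up to terms of value $\ge7$. By \ref{conic}, $\nu$ is still $v_{1,6}$ in the new coordinates.
So we may assume that $L=0$. The coefficient of $y^3$ in $\Phi$ remains non-zero.

Now $G$ has the initial form $q^2+\Phi(t^2,y)|_{z=1}$. If $\Phi|_{z=1}$ had no triple factor,
then Lemma~\ref{cone} would give $c(\Phi(t^2,y)|_{z=1})\ge1/2$, and $G$ would be lc.
Hence $\Phi=z^n\ell^3$, where $\ell$ is a linear form in $x,y$ which has coprime coefficients and
involves $y$. A monomial with $2m+3l+\epsilon\ge7$ satisfies
\begin{equation}\label{four}
m+2l+\epsilon\ge4 .
\end{equation}
Thus $\ord R\ge4$, and $\ord h=3$ forces $n=0$.

Suppose that the coefficient of $y$ in $\ell$ is divisible by $z$. Then $(\ell,y,t,z)$ are
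homogeneous coordinates. Give them the weights $u=(4,3,3,2)$. We have $u(x)\ge4$ and
$u(q)\ge6$, so $u(R)\ge12$ by \eqref{four}. Hence $u(h)\ge12=|u|$, a contradiction. So that
coefficient is a constant, and we can replace $y$ by $\ell$ without changing $\nu$.
Proposition~\ref{key} is proved.

\subsection{End of the proof}
We now optimize among conic valuations. Call a coordinate system together with a pair
$(\alpha,N)$, where $0<\alpha<1$ and $4\le N\le6$, \emph{admissible} if $q^2$ and $y^3$ occur in
the expansion of $f$ and $v_{\alpha,N}(f)\ge N$. We must find admissible data with $N=6$.

Let $v=v_{\alpha,N}$ be admissible with $N<6$. The weights \eqref{wts} are affine in
$(\alpha,N)$, and only finitely many monomials have bounded weight. This gives the following rule.
\begin{equation}\label{move}
\parbox{0.82\textwidth}{If all standard monomials of weight $N$ in $f$ have $v_{1,6}$-weight
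$\ge6$, then a small move of $(\alpha,N)$ towards $(1,6)$ preserves admissibility and
increases $N$.}
\end{equation}
By Proposition~\ref{key}, $4w=v_{\alpha,4}$ for some $\alpha$, these data are admissible, and
\eqref{move} applies. So admissible data with $N>4$ exist.

Each partial derivative lowers an admissible $v$ by at most $N/2$, as one checks on
$x,y,z,t,q$. So $v(J)\ge N/2\ge2$. Since $x^\mu,z^\mu\in J$, we get $\alpha,\beta\ge1/\mu$.
As in Lemma~\ref{opt}(i), it follows that $N$ attains its maximum over all admissible data at a
rational pair $(\alpha,N)$. Assume that this maximum satisfies $4<N<6$.

Put $v=v_{\alpha,N}$. After rescaling $f$ and $y$, we have
\[
f_v=q^2+2qP+y^3+\cdots,
\]
where $P$ and the omitted terms do not involve $q$. Since $\deg P=N/2$ and $\deg y=N/3$, the
polynomial $P$ is at most linear in $y$ and contains no pure power of $y$. Lift it to
$P=xP_1+zP_2+tP_3$, where the $P_i$ are homogeneous polynomials in $x,z,t,y$. Put
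\[
x'=x+P_2,\qquad z'=z+P_1,\qquad t'=t-P_3/2 .
\]
Because $N>4$, each correction has larger weight than the variable it corrects. So
$x',y,z',t'$ are coordinates. Further,
\[
q'=x'z'-t'^2=q+P+(P_1P_2-P_3^2/4),
\]
and the last summand has value $\ge N-2>N/2$. By \ref{conic}, $v$ is again $v_{\alpha,N}$ in
the new coordinates, and the initial form of $q'$ is $q+P$. Next, adding to $y$ a homogeneous
polynomial in the new $x,z,t$ removes the terms in $y^2$. So we may assume that
\[
f_v=q^2+y^3+g_4(a,b)\,y+g_6(a,b).
\]
The data are still admissible.

Since $N<6$, we have $v(f)=N<A(v)$. By Lemmas~\ref{blowup}(i) and \ref{cone}, $f_v$ is not lc
at some point other than $0$. By Lemma~\ref{weier} there is an irreducible homogeneous $p(a,b)$
with $p^4\mid g_4$ and $p^6\mid g_6$.

We claim that we may take $p=a$. This is clear if $g_4=g_6=0$. Otherwise any homogeneous
polynomial with these two divisibility properties has degree $\le N/6<\alpha+\beta$. This excludes
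$a^k-\lambda b^l$ with $\lambda\ne0$ and $k,l\ge2$. So, interchanging $x$ and $z$ if necessary,
$p=a-\lambda b^l$. Let $\lambda\ne0$. As $g_4$ and $g_6$ are even, $p(-a,-b)$ has the divisibility
properties too. If $l$ were even, so would $a^2-\lambda^2b^{2l}$, which was just excluded. Hence $l$
is odd. Then the substitution $a\mapsto p$ is induced by the change of coordinates
\[
x'=x-2\lambda tz^{(l-1)/2}+\lambda^2z^l,\qquad t'=t-\lambda z^{(l+1)/2},
\]
which preserves $q$ and $v$. The claim follows.

Thus $a^4\mid g_4$ and $a^6\mid g_6$. The $v_{1,6}$-weight of $a^ib^jy^kq^l$ is $i+2k+3l$, so
\eqref{move} applies. This contradicts the maximality of $N$. Hence $N=6$, which is case
\ref{main1}(ii). \qed

\section{Proof of Theorem~\ref{main2}}\label{proof2}
We first reduce each case of Theorem~\ref{main1} to a finite list. For positive weights $w$ put
$S_w=\{m\in\ZZ^4_{\ge0}\mid w\cdot m\ge|w|\}$.

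\begin{lemma}\label{toric}
For every positive rational $w$ there is a primitive positive integral $v$ such that
$S_v\supset S_w$ and the general $v$-homogeneous polynomial of degree $|v|$ has an isolated
singularity.
\end{lemma}

The primitive vectors with the last property are Reid's $95$ weight systems
\cite{R}, \cite{F}, \cite{Y}.

\begin{proof}
Choose a positive integral $v$ with $S_v\supset S_w$ and $d=|v|$ minimal. Let $0<s<1$ be such that
$sv_j\in\ZZ$ for some $j$, and put $u=\lceil sv\rceil=sv+\theta$. Then $|u|<d$, so some $m\in S_v$
satisfies $u\cdot m\le|u|-1$. This means that
\[
s\,(v\cdot m-d)+\theta\cdot m\le|\theta|-1 .
\]
Both terms on the left are non-negative. Therefore:
\begin{equation}\label{age}
\parbox{0.82\textwidth}{$|\theta|\ge1$, and if $|\theta|=1$, then there is a monomial of degree $d$
in the variables $x_i$ with $\theta_i=0$.}
\end{equation}
In particular any three of the $v_i$ are coprime.

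Fix $j$ and let $s$ run through the multiples of $1/v_j$. Then $\theta$ runs through the
non-trivial elements of $\frac1{v_j}(v_i)_{i\ne j}$, and $|\theta|$ is the age. So
Theorem~\ref{cyclic} applies. In its first case $v_j\mid d$. In the second, $v_j\mid d-v_e$ for some
$e\ne j$. In the remaining cases \eqref{age} would give $v_j\mid d$. So for each $j$ there is a
monomial of degree $d$ of the form $x_j^k$ or $x_j^kx_{e(j)}$.

Suppose that there is no monomial of degree $d$ in two variables $x_i,x_j$. Then
$e(i),e(j)\notin\{i,j\}$. We claim that $e(i)\ne e(j)$. First, $n=\gcd(v_i,v_j)$ equals $1$.
Otherwise the vectors $\theta$ for $s=1/n$ and $s=1-1/n$ would vanish exactly in the places $i,j$,
and their ages would add up to $2$, contrary to \eqref{age}. Now if $e(i)=e(j)=e$, then $v_iv_j$
divides $d-v_e$. So $d>v_iv_j$, and $d$ is a non-negative integral combination of $v_i$ and $v_j$.
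This contradiction proves the claim.

The claim also shows that any three variables support a monomial of degree $d$. So for each
non-empty set $K$ of indices, either there is a monomial of degree $d$ in the variables $x_K$, or there
are $\#K$ monomials of degree $d$ of the form $x_K^Mx_e$ with distinct $e\notin K$. This is the
criterion \cite[Theorem~8.1]{F} for the general polynomial to have an isolated singularity.
\end{proof}

\begin{lemma}\label{sixv}
If $v_{\alpha,6}(f)\ge6$ for some $0<\alpha<1$, then, possibly after interchanging $x$ and $z$, this
holds for one of the six values of $\alpha$ in Theorem~\ref{main2}.
\end{lemma}
\begin{proof}
We may assume that $\tau=\alpha/\beta\ge1$. The six values correspond to
\[
T=\{n/n'\mid 1\le n'\le n\le6,\ n\equiv n'\bmod2\}
=\{1,\tfrac32,\tfrac53,2,3,5\}.
\]
Write a standard monomial as $a^ib^jy^kq^l$ with $i\equiv j\bmod2$, and put $r=6-2k-3l$. Its weight is
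$\ge6$ if and only if $(i-r)\tau+(j-r)\ge0$. If $i\le r$, this condition survives a decrease of
$\tau$. If $i>r$, it says that $\tau\ge(r-j)/(i-r)$, and this bound is either $\le1$ or in $T$.
So we may replace $\tau$ by the largest element of $T$ not exceeding it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Theorem~\ref{main1} and Lemmas~\ref{toric} and \ref{sixv} give (i)$\Rightarrow$(ii). The implication
(iii)$\Rightarrow$(iv) is trivial, and (iv)$\Rightarrow$(i) follows from \cite{E}.

Assume (ii), and let $v$ be the corresponding valuation, so that $v(f)\ge A(v)$. We first find $g$ with
$v(g)=A(v)$ such that $\{g_v=0\}\subset X_0$ has rational singularities outside the vertex. In the
monomial case take a general homogeneous polynomial of degree $|v|$. In the conic case write
$\alpha/\beta=n/n'$ as in the definition of $T$, and take $g$ with
\[
g_v=q^2+y^3+g_6,\qquad g_6=a^{6-n'}b^{6-n}\bigl(a^{2n'}+b^{2n}\bigr).
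\]
The polynomial $g_6$ is even and of degree $6$, and its factors have multiplicity $\le5$. So outside the
origin of $\CC^4$ the singularities of $\{g_v=0\}$ are products of a disc and Du Val points
$q^2+y^3+s^k$, $k\le5$. They are rational, and so are those of the quotient in $X_0$.

Let $f_0$ be the part of $f$ of weight $A(v)$, possibly zero. In the pencil spanned by $f_0$ and $g_v$,
the non-rational points off the vertex form a closed $\CC^*$-invariant set \cite{E}. Its quotient by
$\CC^*$ is proper over the base of the pencil and misses the member $g_v$. Hence $f_0+\varepsilon g_v$
has rational singularities outside the vertex for all but finitely many $\varepsilon$. For small
$\varepsilon$ the singularity of $f+\varepsilon g$ at $0$ is isolated. Lemma~\ref{blowup}(ii) now
gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We use the weighted B\'ezout inequality: if $h_1,\dots,h_n$ have an isolated common zero at
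$0\in\CC^n$, then its multiplicity is at least $\prod w(h_i)/\prod w_i$.

In case \ref{main1}(i) normalize $|w|=1$. The inequality between the arithmetic and geometric means gives
\[
\mu\ge\prod_i\frac{1-w_i}{w_i}=\prod_i\frac{\sum_{j\ne i}w_j}{w_i}\ge3^4 .
\]
If $\mu=81$, then all $w_i=1/4$, so $\ord f\ge4$. For such $f$ we have $\mu=81$ exactly when the quartic
part has an isolated singularity.

In case \ref{main1}(ii) the derivatives of $f$ with respect to $x,z,t,y$ have $v_{\alpha,6}$-values at least
$3+2\beta$, $3+2\alpha$, $4$, $4$. Regard their expansions as functions on $\CC^5$, and add the equation
$xz-t^2-q$, which has weight $2$. Since $\alpha\beta\le1/4$,
\[
\mu\ge\frac{2\cdot16\,(3+2\alpha)(3+2\beta)}{2\alpha\cdot2\beta\cdot1\cdot2\cdot3}
=\frac{20}{\alpha\beta}+\frac{16}{3}>85 .\qedhere
\]
\end{proof}

\section{Table}\label{tabl}
Below are the six conic cases of Theorem~\ref{main2}. The second column gives the weights of
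$(x,z,t,y,q)$, scaled to be coprime integers, and the third gives the corresponding value $d$ of $A(v)$.
Condition \ref{main1}(ii) means that $f$ is a series in $x,z,t,y$ and $q=xz-t^2$ with all monomials of weight
$\ge d$. One can then take $g=q^2+y^3+g_6$ in Theorem~\ref{main2}(iii).

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cccl}
\hline
$\alpha$ & weights & $d$ & $g_6$\\
\hline
$1/2$ & $(1,1,1,2,3)$ & $6$ & $t(x^3z^2+x^2z^3)$\\
$3/5$ & $(6,4,5,10,15)$ & $30$ & $x^5+xz^6$\\
$5/8$ & $(5,3,4,8,12)$ & $24$ & $t(x^4+xz^5)$\\
$2/3$ & $(4,2,3,6,9)$ & $18$ & $x^4z+x^2z^5$\\
$3/4$ & $(3,1,2,4,6)$ & $12$ & $t(x^3z+x^2z^4)$\\
$5/6$ & $(5,1,3,6,9)$ & $18$ & $t(x^3+x^2z^5)$\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{AGV}
\bibitem[AGV]{AGV}
V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko,
\emph{Singularities of differentiable maps}, Vol.~I, Birkh\"auser, 1985.

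\bibitem[CG]{CG}
A.~Corti, V.~Golyshev,
\emph{Hypergeometric equations and weighted projective spaces},
Sci. China Math. \textbf{54} (2011), 1577--1590.

\bibitem[D]{D}
A.~Durfee,
\emph{Fifteen characterizations of rational double points and simple critical points},
Enseign. Math. \textbf{25} (1979), 131--163.

\bibitem[E]{E}
R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations},
Invent. Math. \textbf{47} (1978), 139--147.

\bibitem[F]{F}
A.~R.~Iano-Fletcher, \emph{Working with weighted complete intersections},
in: Explicit birational geometry of 3-folds, Cambridge Univ. Press, 2000, 101--173.

\bibitem[II]{II}
M.-N.~Ishida, N.~Iwashita,
\emph{Canonical cyclic quotient singularities of dimension three},
Adv. Stud. Pure Math. \textbf{8} (1987), 135--151.

\bibitem[I]{I}
S.~Ishii,
\emph{Hypersurface non-rational singularities which look canonical from their Newton boundaries},
Math. Z. \textbf{237} (2001), 125--147.

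\bibitem[IP]{IP}
S.~Ishii, Yu.~Prokhorov, \emph{Hypersurface exceptional singularities},
Internat. J. Math. \textbf{12} (2001), 661--687.

\bibitem[IW]{IW}
S.~Ishii, K.~Watanabe, \emph{A geometric characterization of a simple $K3$ singularity},
T\^ohoku Math. J. \textbf{44} (1992), 19--24.

\bibitem[Kk]{Kk}
M.~Kawakita, \emph{Inversion of adjunction on log canonicity},
Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[Ka]{Ka}
Y.~Kawamata, \emph{On Fujita's freeness conjecture for 3-folds and 4-folds},
Math. Ann. \textbf{308} (1997), 491--505.

\bibitem[K]{K}
J.~Koll\'ar, \emph{Singularities of pairs},
Proc. Sympos. Pure Math. \textbf{62}, Part~1 (1997), 221--287.

\bibitem[KM]{KM}
J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge Univ. Press, 1998.

\bibitem[M]{M}
D.~Morrison, \emph{Canonical quotient singularities in dimension three},
Proc. Amer. Math. Soc. \textbf{93} (1985), 393--396.

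\bibitem[R]{R}
M.~Reid, \emph{Canonical 3-folds},
in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980, 273--310.

\bibitem[S]{S}
K.~Saito, \emph{Einfach-elliptische Singularit\"aten},
Invent. Math. \textbf{23} (1974), 289--325.

\bibitem[V]{V}
A.~N.~Varchenko, \emph{Newton polyhedra and estimation of oscillating integrals},
Funct. Anal. Appl. \textbf{10} (1976), 175--196.

\bibitem[Y]{Y}
T.~Yonemura, \emph{Hypersurface simple $K3$ singularities},
T\^ohoku Math. J. \textbf{42} (1990), 351--380.
\end{thebibliography}
\end{document}
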